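\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\sL}{\mathsf L}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{The Fate of Right Angles in Vortex Patches}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a right-angled corner of a vortex patch is a cusp or a flat point at every small positive time, provided an explicit integral of the data is nonzero. The sign of the integral decides which. A non-square rectangle develops exactly two cusps, while all four corners of a square flatten. The same instability destroys the Bahouri--Chemin cross under arbitrarily small smooth perturbations. We also show that crosses are the only scale-invariant profiles with divergent strain that a fluid particle can carry for more than countably many instants.
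\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\omega$ solve the two-dimensional Euler equations
\begin{equation}\label{euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\Delta^{-1}\omega
\end{equation}
on $\bbR^2$. For $\omega_0\in L^1\cap L^\infty$, Yudovich's theorem \cite{Yud} gives a unique global solution, carried by a flow $\Phi_t$ of area-preserving homeomorphisms. If $\omega_0=\mathbf 1_{\Omega_0}$, the solution is the \emph{vortex patch} $\mathbf 1_{\Omega(t)}$, where $\Omega(t)=\Phi_t(\Omega_0)$. We study the solution near the particle $X(t)=\Phi_t(0)$.

\vspace{0.1in}
\noindent$\bullet$ \textbf{Corners}
\vspace{0.05in}

A smooth patch boundary stays smooth \cite{Che,BeCo}. If the boundary is singular on a closed set, the rest of it stays smooth \cite{Dan}. At a corner, $\nabla u$ diverges like $|\ln r|$, where $r$ is the distance to the tip, so the corner can change in zero time. The computations in \cite{CaSo,CoDa} indicate that acute corners close and obtuse corners open. Elgindi and Jeong \cite{EJ} proved that such corners cannot evolve continuously. Elgindi and Jo \cite{EJo} then proved that an acute corner becomes a cusp, in the sense that
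\[
G(t,r)=\frac{|\Omega(t)\cap B_r(X(t))|}{|B_r|}
\]
tends to zero as $r\to0$ along suitable times $t=t(r)\to0$. They ask what happens at a fixed positive time.

\vspace{0.1in}
\noindent$\bullet$ \textbf{The right angle}
\vspace{0.05in}

The sides of a right angle are the eigendirections of the divergent part of $\nabla u$. It is therefore an equilibrium of the leading-order dynamics used in \cite{EJ,EJo}, which gives no information about its evolution. Right angles can survive: they occur on rotating patches, as predicted by Overman \cite{Ove} and proved by Huang, Tong and Zheng \cite{HTZ}. On the other hand, \cite{EJ} shows that the evolution of a right angle is generically ill-posed within the class of corners, without determining what the corner becomes. To our knowledge this has been open even for the square.

\vspace{0.1in}
\noindent$\bullet$ \textbf{Crosses}
\vspace{0.05in}

More generally, call a vorticity profile a \emph{cross} if it is constant on each of the four quadrants of some orthonormal frame. The best known cross is $\sgn(x_1x_2)$, which Bahouri and Chemin \cite{BaCh} used to show that the H\"older exponent of $\Phi_t$ can decay exponentially in time. Odd symmetry in both variables keeps that cross in place. Here we impose no symmetry.

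\vspace{0.1in}
\noindent$\bullet$ \textbf{Goal of this paper}
\vspace{0.05in}

We determine the evolution of right angles, and of general crosses, under an explicit non-degeneracy condition. The description holds at every fixed time in an interval $(0,T]$. It does not extend to all times, and we do not prove that the sides are $C^1$ up to the tip; see Section~\ref{sec:questions}.

\subsection{Main theorems}

Let $Q=\{x_1>0,\ x_2>0\}$.

\begin{definition}
A bounded measurable set $\Omega_0$ has a \emph{regular right angle} at the origin if, for some $C,\gamma>0$, it coincides with $Q$ near the origin outside the set $\{\operatorname{dist}(x,\partial Q)\le C|x|^{1+\gamma}\}$.
\end{definition}

After a rigid motion, every $90^\circ$ corner with $C^{1,\gamma}$ sides is of this form. Define
\begin{equation}\label{s0}
s_0=-\frac1{2\pi}\lim_{r\to0}\int_{|x|>r}\frac{x_1^2-x_2^2}{|x|^4}\,\omega_0(x)\,dx .
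\end{equation}
If $\Omega_0$ is a polygon with outer normal $n$ and $s_0=0$, define also
\begin{equation}\label{s1}
s_1=-\frac1{2\pi}\int_{\partial\Omega_0}\frac{x_1^2-x_2^2}{|x|^4}\Big(u_0(x)-u_0(0)-\frac38x^\perp\Big)\cdot n\,dS .
\end{equation}
This integral converges, by the proof of Lemma~\ref{lem:outer}. Finally, put
\[
\varrho(r)=\exp\Big(-\frac13\Big(\ln\ln\frac1r\Big)^2\Big).
\]

\begin{maintheorem}[Right angles]\label{thm:patch}
Let $\Omega_0$ have a regular right angle at the origin. Assume either that $s_0\ne0$, in which case we set $k=0$, or that $\Omega_0$ is a polygon with $s_0=0\neq s_1$, in which case we set $k=1$. Then there are $T>0$ and unit vectors $e(t)$, with $e(t)\to(1,0)$ as $t\to0$, such that the following holds for each $t\in(0,T]$ and all $r$ small enough depending on $t$.
\begin{enumerate}
\item If $s_k>0$, the corner is a cusp. The set $\Omega(t)\cap B_r(X(t))$ lies within distance $r\varrho(r)$ of the ray $X(t)+\bbR_+e(t)$, and
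\begin{equation}\label{rate}
G(t,r)=\exp\Big(-\Big(\frac{k+1}2+o(1)\Big)\Big(\ln\ln\frac1r\Big)^2\Big)\qquad\text{as }r\to0 .
\end{equation}
\item If $s_k<0$, the corner is flat. In $B_r(X(t))$, the set $\Omega(t)$ coincides with the half-plane $\{(x-X(t))\cdot e(t)^\perp>0\}$ outside the $r\varrho(r)$-neighborhood of its boundary line.
\end{enumerate}
\end{maintheorem}

\begin{corollary}\label{cor:rect}
If $\Omega_0$ is a square, all four corners are flat for small $t>0$. If $\Omega_0$ is any other rectangle, then for small $t>0$ two corners are cusps and two are flat. The cusps are at the corners where a long side ends when $\partial\Omega_0$ is traversed counterclockwise.
\end{corollary}

Theorem~\ref{thm:patch} comes from a statement about all crosses. Let $g$ be constant on each coordinate quadrant, and let $J_j$ be its counterclockwise jump across the ray $\theta=j\pi/2$, for $j\in\mathbb Z/4\mathbb Z$. The strain of $g$ diverges exactly when $J_0+J_2\ne0$. After a rotation by $\pi/2$, if necessary, and a rescaling of time, we may then assume
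\[
J_0+J_2=1,\qquad J_1+J_3=-1 .
\]
For $g=\mathbf 1_Q$ the jumps are $(J_0,J_1,J_2,J_3)=(1,-1,0,0)$.

\begin{definition}\label{def:cross}
A function $\omega_0\in L^1\cap L^\infty$ has a \emph{regular cross} at the origin if, for such a $g$ and some $r_0,C>0$ and $\gamma\in(0,1]$, it equals $g$ in $B_{r_0}$ outside the sets
\[
\Gamma_j=\{0\}\cup\{0<|x|\le r_0,\ |\theta-j\pi/2|\le C|x|^\gamma\},\qquad J_j\ne0 .
\]
The cross is \emph{non-degenerate} in the following three cases, each of which comes with an integer $k$ and two signs $\sigma_1,\sigma_3$.
\begin{enumerate}
\item[(I)] $(J_0-J_2)J_1J_3\ne0$. Here $k=0$, $\sigma_1=-\sgn((J_0-J_2)J_3)$ and $\sigma_3=\sgn((J_0-J_2)J_1)$.
\item[(II)] $(J_0-J_2)J_1J_3=0$ and $s_0\ne0$. Here $k=0$ and $\sigma_1=\sigma_3=-\sgn s_0$.
\item[(III)] $g=\mathbf 1_Q$ and $\omega_0=\mathbf 1_{\Omega_0}$ for a polygon with $s_0=0\ne s_1$. Here $k=1$ and $\sigma_1=\sigma_3=-\sgn s_1$.
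\end{enumerate}
Let $\omega^+$ be the value of $g$ on the first quadrant if $\sigma_1>0$, and on the second otherwise. Let $\omega^-$ be its value on the third quadrant if $\sigma_3>0$, and on the fourth otherwise.
\end{definition}

\begin{maintheorem}[Instability of crosses]\label{thm:cross}
Let $\omega_0$ have a non-degenerate regular cross at the origin. There are $T>0$ and unit vectors $e(t)$, with $e(t)\to(1,0)$ as $t\to0$, such that for each $t\in(0,T]$:
\begin{enumerate}
\item For all small $r$, we have $\omega(t,x)=\omega^\pm$ on $\{x\in B_r(X(t)):\pm(x-X(t))\cdot e(t)^\perp>r\varrho(r)\}$.
\item The velocity is Lipschitz at the point $X(t)$, and
\[
\limsup_{x\to X(t)}\frac{|u(t,x)-u(t,X(t))|}{|x-X(t)|}=\big(1+o(1)\big)\frac{(k+1)\ln(1/t)}{2t}\qquad\text{as }t\to0 .
\]
\item As $x\to0$, we have $|\Phi_t(x)-X(t)|=|x|\exp\big(O\big((\ln\ln(1/|x|))^2\big)\big)$.
\end{enumerate}
\end{maintheorem}

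\begin{remark}
Let $\omega_0$ be odd in both variables and equal to $\sgn(x_1x_2)$ near the origin. Then the cross persists, and particles on the $x_2$-axis approach the origin like $|x|^{e^{ct}}$, as in \cite{BaCh}. Now add any smooth function that is compactly supported away from the origin and makes $s_0\ne0$. However small this function is, case (II) applies. For small $t>0$, two opposite quadrants have collapsed to cusps, the velocity is Lipschitz at $X(t)$, and $\Phi_t$ is H\"older continuous at the origin with every exponent below one.
\end{remark}

Our last result explains why crosses deserve special attention. We say that $\omega(t)$ has \emph{profile} $g\in L^\infty(S^1)$ if $\omega(t,X(t)+r\,\cdot)\to g(\theta)$ in $L^1(B_1)$ as $r\to0$. A profile is \emph{balanced} if $\int e^{2i\theta}g\,d\theta=0$, that is, if it generates no divergent strain.

\begin{maintheorem}[Only crosses can last]\label{thm:rigid}
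Let $\omega_0\in L^1\cap L^\infty$. There are at most countably many $t\in\bbR$ at which $\omega(t)$ has a profile that is neither balanced nor a cross.
\end{maintheorem}

In particular, a particle of an arbitrary vortex patch can be the tip of an acute or obtuse corner only at countably many times.

\subsection{Some related works}

\begin{itemize}
\item Corners: The closest works are \cite{EJ,EJo}. The time variable $t|\ln r|$ and the idea of a self-similar effective system are taken from them. Measuring the error by the angular size of a symmetric difference follows \cite{EJo}. Theorem~\ref{thm:rigid} is related to the ill-posedness results of \cite{EJ}, but assumes no regularity of the profile and no continuity in time. Jeon and Jeong \cite{JJ} proved instantaneous bending of corners for a family of active scalar equations.

\item The velocity near a point: Lemma~\ref{lem:key} is a variant of the decompositions of Kiselev and \v Sver\'ak \cite{KS} and of Elgindi and Jeong \cite{EJ}. The logarithmic loss in its part (b) is the usual one in Yudovich theory.

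\item Persistent right angles: The rotating patches of \cite{HTZ} show that Theorem~\ref{thm:patch} cannot hold for every right angle. The balanced profiles include the $m$-fold symmetric ones with $m\ge3$, whose persistence is studied in \cite{EJ}.
\end{itemize}

\subsection{Heuristics of proof}

At distance $r=e^{-\ell}$ from a right angle, the flow is a hyperbolic strain of size $\ell/2\pi$. It stretches one side and compresses the other. The direction of the compressed side is unstable, with growth rate $\ell/\pi$.

The perturbation that starts this instability is the bounded, off-diagonal part $s(t)$ of the strain, which comes from the rest of the patch. Displaced sides also generate strain, which acts on all smaller scales. The resulting linear system can be solved exactly, and the opening angle changes by
\[
-2\int_0^tI_0\Big(\frac{\ell(t-t')}{\pi}\Big)s(t')\,dt',
\]
where $I_0$ is the modified Bessel function. Since $I_0>0$, the sign of $s$ near $t=0$ decides between closing and opening.

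If $s(t)\approx s_kt^k$, the change has size one along a front $\ell=\ell_f(t)\approx\pi(k+1)\ln(1/t)/t$. This front comes in from $\ell=\infty$. At scales larger than the front's, the right angle is still intact. These scales exert a strain of size $\ell_f/2\pi$ on all smaller ones, and align both sides there with the stretching direction. Aligned sides generate almost no further strain, which is why the picture persists up to a fixed time.

Two points need care. First, we must follow the instability over about $\ln\ell$ exponential growth times, so the errors must grow at essentially the same rate as the signal. Second, infinitely many scales change in zero time, so a continuity argument cannot be run on all of them at once. We run it on finitely many scales, with an inner edge that moves outward faster than the fluid. No derivative of the boundary is ever estimated.

\subsection{Outline of the paper}

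Section~\ref{sec:effective} contains the velocity decomposition, the proof of Theorem~\ref{thm:rigid}, and the solution of the effective system. In Section~\ref{sec:perturb} we control the Euler solution on both sides of the front, and prove Theorems~\ref{thm:patch} and~\ref{thm:cross} and Corollary~\ref{cor:rect}. Constants $C,c>0$ may depend on $\omega_0$.

\section{The Effective System}\label{sec:effective}

We identify $\bbR^2$ with $\mathbb C$, write $z=e^{-\ell+i\theta}$, and call $\ell$ the \emph{level} of $z$.

\subsection{The velocity near a point}

For $f\in L^1\cap L^\infty$, define
\begin{equation}\label{defA}
A(\ell)=\Lambda(\ell)+ia(\ell)=\frac1{2\pi i}\int_{|z'|>e^{-\ell}}\frac{f(z')}{\bar z'^{\,2}}\,dz',
\qquad\text{so that}\qquad
\partial_\ell A=\frac1{2\pi i}\int_0^{2\pi}e^{2i\theta}f\,d\theta .
\end{equation}
Here $dz'$ is area measure. For $f=\omega_0$, the limit of $a(\ell)$ as $\ell\to\infty$ is the number $s_0$ in \eqref{s0}.

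\begin{lemma}\label{lem:key}
The velocity $u=\nabla^\perp\Delta^{-1}f$ satisfies
\begin{equation}\label{key}
\frac{u(z)-u(0)}z=e^{-2i\theta}A(\ell)+B[f](z),
\end{equation}
where $B$ is a linear operator, defined on all of $L^\infty$, with the following properties.
\begin{enumerate}
\item[(a)] $|B[f]|\le C\|f\|_\infty$.
\item[(b)] If, on the circle of each level $\ell'$, the function $f$ vanishes outside a set of angular measure $\rho e^{3|\ell'-\ell|/4}$, then $|B[f](z)|\le C\|f\|_\infty\,\rho\ln(2+1/\rho)$.
\item[(c)] If $g(\theta)$ is a step function with mean $\bar g$ and jumps $J_j$ at the angles $\theta_j$, then
\[
\Im B[g]=\frac{\bar g}2+\sum_jJ_jK(\theta-\theta_j),\qquad
\frac1{2\pi i}\int_0^{2\pi}e^{2i\theta}g\,d\theta=\frac1{4\pi}\sum_jJ_je^{2i\theta_j}.
\]
Here $K$ is the periodic Lipschitz function equal to $\frac{(\pi-\phi)\sin^2\phi}{2\pi}-\frac{\sin2\phi}{8\pi}$ for $\phi\in[0,2\pi]$.
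\end{enumerate}
\end{lemma}

\begin{proof}
The Biot--Savart law gives \eqref{key} with
\[
B[f](z)=\frac{ie^{-2i\theta}}{2\pi}\int\Big(\frac1{\bar z'(\bar z-\bar z')}+\frac{\mathbf 1_{|z'|>|z|}}{\bar z'^{\,2}}\Big)f(z')\,dz' .
\]
Since $dz'=|z'|^2d\ell'd\theta'$, we get
\begin{equation}\label{kernel}
|B[f](z)|\le\frac1{2\pi}\iint\frac{\min(|z|,|z'|)}{|z-z'|}\,|f(z')|\,d\ell'\,d\theta' .
\end{equation}
The kernel is $O(e^{-|\ell-\ell'|})$ for $|\ell-\ell'|\ge1$. Otherwise it is $O((|\ell-\ell'|+|\theta-\theta'|)^{-1})$, and its integral over angles in a set of measure $\rho$ is $O(\ln(1+\rho/|\ell-\ell'|))$. This proves (a) and (b).

For (c), take $f=\cos(n\theta)\mathbf 1_{|z|<R}$ and let $R\to\infty$. For $n\ne2$, the stream function in $B_R$ is $r^2\cos(n\theta)/(4-n^2)$ plus a harmonic polynomial, which does not contribute in the limit. For $n=2$ it is $(\frac14\ln\frac rR-\frac1{16})r^2\cos2\theta$. Thus $g\mapsto\Im B[g]$ is the Fourier multiplier with $m_n=2/(4-n^2)$ for $|n|\ne2$ and $m_{\pm2}=1/8$. Summing the series $\sum_{n\ge1}m_n\sin(n\phi)/(\pi n)$ gives $K$. The second formula is an integration by parts.
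\end{proof}

We apply the lemma to $\omega(t,X(t)+\cdot)$. The level of every particle then satisfies
\begin{equation}\label{drift}
|\dot\ell|\le|A(t,\ell)|+C\le C(1+\max(\ell,0)).
\end{equation}

\subsection{Proof of Theorem~\ref{thm:rigid}}

Regard a profile $g$ as a homogeneous function of degree zero, and let $\|\cdot\|$ be the norm of $L^1(B_1)$. Let $S[g]$ be the symmetric traceless matrix $z\mapsto\frac{\bar z}{2\pi i}\int e^{2i\theta}g\,d\theta$. The map $M\mapsto S[g\circ M^{-1}]$ is bounded on $SL_2(\bbR)$, and a change of variables shows that it is smooth. Hence
\begin{equation}\label{selfsim}
M'(\tau)=\Big(\int_0^1S\big[g\circ M(\sigma\tau)^{-1}\big]\,d\sigma\Big)M(\tau),\qquad M(0)=I,
\end{equation}
has a unique solution on $[-1,1]$.

\begin{lemma}\label{lem:selfsim}
If $\omega(t_0)$ has profile $g$, $|\tau|\le1$ and $t=t_0+\tau/L$, then
\[
\big\|\omega(t,X(t)+e^{-L}\cdot)-g\circ M(\tau)^{-1}\big\|\to0\qquad\text{as }L\to\infty .
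\]
\end{lemma}

\begin{proof}
Take $t_0=0$ and consider $|t|\le1/L$ and $0\le\ell\le L$. Let $M_\ell(t)$ be the linear flow of $\dot z=A(t,\ell)\bar z$. Since $|A|\le CL$ and $|\partial_\ell A|\le C$, the matrices $M_\ell^{\pm1}$ are bounded and $|\partial_\ell M_\ell|\le C/L$. By Lemma~\ref{lem:key}(a),
\[
e^\ell\big(\Phi_t(e^{-\ell}z)-X(t)\big)=M_\ell(t)z+O(1/L),
\]
locally uniformly in $z\ne0$. Both maps preserve area. Approximating $g$ by continuous functions, we find that $\omega(t,X(t)+e^{-\ell}\cdot)-g\circ M_\ell(t)^{-1}\to0$ in $L^1_{\rm loc}$, uniformly for $\sqrt L\le\ell\le L$. By \eqref{defA}, the matrix that generates $M_\ell$ is therefore
\[
\int_0^\ell S\big[g\circ M_{\ell'}(t)^{-1}\big]\,d\ell'+o(L).
\]
The matrices $M(t\ell)$ solve the same system without the error term. Gr\"onwall's inequality for $\sup_{\ell\le L}|M_\ell(t)-M(t\ell)|$ finishes the proof.
\end{proof}

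Suppose that $g\circ M(\tau)^{-1}=g$ for all $\tau\in[0,1]$, or for all $\tau\in[-1,0]$. Then \eqref{selfsim} gives $M(\tau)=e^{\tau S[g]}$ on that interval. Either $S[g]=0$, or $g$ is invariant under a hyperbolic flow with orthogonal axes. So $g$ is balanced or a cross.

For rational $\varepsilon,r_1>0$, let $E_{\varepsilon,r_1}$ be the set of times $t$ at which $\omega(t)$ has a profile $g_t$ such that
\begin{itemize}
\item $\|\omega(t,X(t)+r\,\cdot)-g_t\|\le\varepsilon$ for all $r\le r_1$;
\item $\|g_t\circ M(\tau)^{-1}-g_t\|>4\varepsilon$ for some positive and some negative $\tau\in[-1,1]$, where $M$ solves \eqref{selfsim} for $g_t$.
\end{itemize}
These sets cover the times in Theorem~\ref{thm:rigid}. It suffices to show that their points are isolated.

Suppose that $t_n\to t_0$ within $E_{\varepsilon,r_1}$, say with $t_n>t_0$, and let $\tau>0$ be as above for $t_0$. Comparison at the radius $r_1$ gives $\|g_{t_n}-g_{t_0}\|\le2\varepsilon+o(1)$. Lemma~\ref{lem:selfsim} with $L=\tau/(t_n-t_0)$ gives $\|g_{t_n}-g_{t_0}\circ M(\tau)^{-1}\|\le\varepsilon+o(1)$. These two bounds contradict the choice of $\tau$. \qed

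\subsection{Linearization at a cross}

From now on, $\omega_0$ has a non-degenerate regular cross $g$. Since $K(0)=K(\pi)=0$ and $K(\pm\pi/2)=\pm1/4$, the value of $\Im B[g]$ on the ray $\theta=j\pi/2$ is
\[
\varpi_j=\frac{\bar g}2+\frac{J_{j-1}-J_{j+1}}4 .
\]
We use the rotating coordinate
\[
z=e^{-i\varpi t}(x-X(t)),\qquad \varpi=\frac{\bar g}2+\frac{(J_0-J_2)(J_3-J_1)}4,
\]
and compute $A$ and $B$ in this coordinate. For $g=\mathbf 1_Q$ we have $\varpi=3/8$. The differences $f_j=\varpi_j-\varpi$ are
\[
f_0=\tfrac12(J_3-J_1)J_2,\quad f_2=-\tfrac12(J_3-J_1)J_0,\quad
f_1=-\tfrac12(J_0-J_2)J_3,\quad f_3=\tfrac12(J_0-J_2)J_1 .
\]
By \eqref{key}, a particle at the angle $\theta=j\pi/2+\delta$ obeys
\begin{equation}\label{delta}
\dot\delta=(-1)^j\big(a\cos2\delta-\Lambda\sin2\delta\big)+f_j+R,\qquad R=\Im B[\omega](z)-\varpi_j .
\end{equation}

Suppose for a moment that, at each level, $\omega$ is a step function with jumps $J_j$ at the angles $j\pi/2+d_j$, where the $d_j$ are small. By Lemma~\ref{lem:key}(c), to first order we have $\partial_\ell\Lambda=1/2\pi$ and $\partial_\ell a=\frac1{2\pi}\sum_j(-1)^jJ_jd_j$. This suggests the \emph{effective system}
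\begin{equation}\label{eff}
\partial_td_j=(-1)^j(\alpha-\lambda d_j)+f_j,\qquad
\alpha=s_kt^k+\frac1{2\pi}\int_0^\ell\sum_j(-1)^jJ_jd_j\,d\ell',\qquad d_j|_{t=0}=0 .
\end{equation}
Here and below,
\[
\lambda=\frac\ell\pi,\qquad\xi=\lambda t .
\]

\subsection{Solution of the effective system}

Let $\nu=1,\frac32,\frac52$ in cases (I), (II), (III) respectively, and put
\[
D(t,\ell)=t^{k+1}e^\xi(3+\xi)^{-\nu}.
\]

\begin{lemma}\label{lem:eff}
The system \eqref{eff} has a solution such that, for every $j$ with $J_j\ne0$,
\[
|d_j|\le CD,\qquad|\partial_\ell d_j|\le CtD .
\]
If in addition $j$ is odd and $\xi$ is large, then $\sigma_jd_j\ge cD$.
\end{lemma}

\begin{proof}
Note that $J_0f_0+J_2f_2=J_1f_1+J_3f_3=0$. Hence the averages $d_+=J_0d_0+J_2d_2$ and $d_-=-J_1d_1-J_3d_3$ satisfy
\[
\partial_td_\pm=\pm(\alpha-\lambda d_\pm),\qquad\partial_\lambda\alpha=\tfrac12(d_++d_-).
\]
Take the Laplace transform in $t$, with dual variable $p$, and write $s(t)=s_kt^k$. Then $\hat d_\pm=\pm\hat\alpha/(p\pm\lambda)$ and $\partial_\lambda\hat\alpha=-\lambda\hat\alpha/(p^2-\lambda^2)$. Thus
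\[
\hat\alpha=\hat s\,\frac{\sqrt{p^2-\lambda^2}}p,\qquad
\hat d_\pm=\pm\hat s\,\frac{p\mp\lambda}{p\sqrt{p^2-\lambda^2}} .
\]
Since $(p^2-\lambda^2)^{-1/2}$ is the transform of $I_0(\lambda t)$, we obtain
\[
d_\pm=\pm s_k\int_0^t\mathcal K_\pm(\lambda t')(t-t')^k\,dt',\qquad
\mathcal K_\pm(\xi)=I_0(\xi)\mp\int_0^\xi I_0 .
\]
The individual deviations are
\[
d_j=d_++f_j\frac{1-e^{-\xi}}\lambda\quad(j\text{ even}),\qquad
d_j=d_-+f_j\frac{e^\xi-1}\lambda\quad(j\text{ odd}).
\]

The function $\mathcal K_-$ is comparable to $e^\xi(3+\xi)^{-1/2}$, and it bounds $|\mathcal K_+|$ and $|\mathcal K_\pm'|$ up to a constant. So $-d_-$ is $s_k$ times a positive function comparable to $t^{k+1}e^\xi(3+\xi)^{-k-3/2}$. In case (I), the terms $f_j(e^\xi-1)/\lambda$ are nonzero and dominate $d_-$ for large $\xi$. In case (II), $f_j=0$ for each odd $j$ with $J_j\ne0$. In case (III), $f_j=0$ for each $j$ with $J_j\ne0$. The lemma follows.
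\end{proof}

\section{Perturbation Estimates}\label{sec:perturb}

\subsection{Set-up}

For $J_j\ne0$, we call $\Phi_t(\Gamma_j)$ the $j$-th \emph{interface}. The \emph{deviation} of one of its particles is $\delta=\theta-j\pi/2$. By \eqref{drift}, there is $\ell_*$ such that, for $t\le1$, all particles of level at least $\ell_*$ come from the open ball $B_{r_0}$. In that region we have two elementary facts:
\begin{itemize}
\item Each interface is compact and connected, so it meets the circle of every level.
\item Off the interfaces, $\omega$ is locally constant in $(t,z)$.
\end{itemize}
By the second fact, as long as the interfaces at a given level stay in disjoint arcs that move continuously, the arcs between them keep their initial values of $\omega$.

Fix a small $\delta_0>0$, to be chosen in Proposition~\ref{prop:before}. The \emph{front} $\ell_f(t)$ is defined for small $t$ by
\[
D(t,\ell_f(t))=\delta_0 .
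\]
Taking logarithms, we see that $t\ell_f(t)$ is decreasing in $t$, and that
\begin{equation}\label{front}
\ell_f(t)=\big(1+o(1)\big)\frac{\pi(k+1)\ln(1/t)}t,\qquad -2\le\frac{d\ln\ell_f}{d\ln t}\le-1 .
\end{equation}
By \eqref{drift}, for small times the front overtakes each particle at most once, and no particle crosses back.

\subsection{The outer scales}

In this subsection and the next, we fix a small time $h$ and work on $[0,h]$. Put
\[
\sL=\ln(1/h),\qquad\ell_0=100\sL/\gamma .
\]

\begin{lemma}\label{lem:outer}
Let $0\le t\le h$ and $\ell_0/2\le\ell\le2\ell_0$. Then $a(t,\ell)=s_kt^k+O(h^{k+1/3})$, and the interface particles of level $\ell$ satisfy $|\delta|\le Ch^{k+1}\sL^2$.
\end{lemma}

\begin{proof}
Let $V$ be the velocity in the coordinate $z$, and let $\kappa=\cos(2\theta)/|z|^2$. The transport equation gives, for almost every $\ell$ and $t$,
\begin{equation}\label{adot}
-2\pi\,\partial_ta(t,\ell)=\int_{|z|>e^{-\ell}}\omega\,V\cdot\nabla\kappa\,dz+\int_{|z|=e^{-\ell}}\omega\,\kappa\,V\cdot\frac z{|z|}\,dS .
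\end{equation}
For levels in $[\ell_0/8,20\ell_0]$ we have $|V|\le C\sL|z|$, and hence $|\partial_ta|\le C\sL^2$ and $|\dot\delta|\le C\sL$. Initially, $|a-s_0|$ and $|\delta|$ are at most $h^{10}$ at these levels. Thus
\begin{equation}\label{crude}
a=s_0+O(h\sL^2),\qquad|\delta|\le Ch\sL\qquad\text{for }\ell_0/8\le\ell\le20\ell_0 .
\end{equation}
This proves the lemma for $k=0$.

Now let $k=1$, so that $\Omega_0$ is a polygon. At $t=0$, the divergence theorem turns \eqref{adot} into the integral \eqref{s1}, taken over $\partial\Omega_0\setminus B_{e^{-\ell}}$. On the two sides adjacent to the origin, $V\cdot n=O(|z|^2)$. Indeed, in \eqref{delta} we have $\delta=f_j=0$ there, $a=s_0=0$ for large $\ell$, and $R=O(e^{-\ell})$ by \eqref{kernel}. So \eqref{s1} converges, and the omitted part is $O(e^{-\ell})$.

For $t\le h$, the difference $\omega(t)-\omega(0)$ is supported on a set of angular measure $O(h\sL)$ at each level in $[\ell_*,20\ell_0]$. At levels below $\ell_*$, it is supported on a set of area $O(h)$. By \eqref{defA} and \eqref{kernel}, $|V(t)-V(0)|\le h^{1/2}\sL^C|z|$ on the supports of $\omega(t)$ and $\omega(0)$, at levels up to $8\ell_0$. Inserting this in \eqref{adot} gives $\partial_ta=s_1+O(h^{1/3})$ for $\ell_0/8\le\ell\le8\ell_0$. This proves the statement about $a$.

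Finally, \eqref{crude} and Lemma~\ref{lem:key}(b),(c) give $|R|\le Ch\sL^2$ for interface particles with levels in $[\ell_0/3,4\ell_0]$. For them, \eqref{delta} yields $|\dot\delta|\le Ch\sL^2$.
\end{proof}

\subsection{Before the arrival of the front}

\begin{proposition}\label{prop:before}
If $\delta_0$ is small enough, there is $c_0>0$ such that the following holds at time $h$ and level $\ell_f(h)$, for all small $h$.
\begin{enumerate}
\item All interface particles satisfy $|\delta|\le1/10$, and those with $j$ odd satisfy $\sigma_j\delta\ge c_0$.
\item $\omega=\omega^\pm$ at $\theta=\pm\pi/2$.
\item $|A-\ell_f(h)/2\pi|\le C/h$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1. The barrier.} Write $\ell_1=\ell_f(h)$ and
\[
\Delta(t,\ell)=h^{k+1}e^\xi(3+\xi)^{-\nu}.
\]
Then $\Delta\ge D$, with equality at $t=h$. Define $\cE=\cE_1+\cE_2+\cE_3$, where
\[
\cE_1=h^{k+5/4}e^{t/h+\xi}(1+\xi)^{M_1},\qquad
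\cE_2=M_2\Delta^3,\qquad
\cE_3=h^{M_4}e^{M_3\ell_1t+(\ell-\ell_1)/2}.
\]
The constants $M_1,M_2,M_3$ are large. Since $h\ell_1\le C\sL$, we can then choose $M_4$ so that $\cE_3\le h^{10}$ for $\ell\le\ell_1$. Next we take $\delta_0$ small, and finally $h$ small. In this proof, the letter $C$ denotes constants that do not depend on these choices.

Consider the compact region
\[
\mathcal R=\{0\le t\le h,\ \ell\ge\ell_0,\ \cE_3\le1\}.
\]
In $\mathcal R$ we have $\ell\le\ell_1+2M_4\sL$. Hence $\xi\le3\sL$, $\Delta\le2\delta_0$ and $\cE_1+\cE_2\le\Delta$ there. We claim that all interface particles in $\mathcal R$ satisfy
\begin{equation}\label{claim}
|\delta-d_j(t,\ell)|\le\cE .
\end{equation}
This holds strictly at $t=0$. We assume it up to some time and show that it stays strict.

By \eqref{drift}, $\cE_3$ increases along trajectories. So a particle in $\mathcal R$ has had $\cE_3\le1$ at all earlier times, and its level has always been at least $3\ell_0/4$.

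\textbf{Step 2. Consequences of the claim.} At each level in $\mathcal R$, the vorticity differs from the step function with jumps $J_j$ at $j\pi/2+d_j$ on a set of angular measure at most $C\cE$. It differs from $g$ only within an angle $C(\Delta+\cE_3)$ of the axes. The second statement is trivially true at the deeper levels, where $\cE_3>1$. By \eqref{defA}, Lemma~\ref{lem:key}(c) and Lemma~\ref{lem:outer},
\begin{equation}\label{strain}
\begin{gathered}
|a-\alpha|\le Ch^{k+1/3}+C\int_{\ell_0}^\ell(\cE+\Delta^3)\,d\ell',\qquad
|a|\le C+C\int_{\ell_0}^\ell(\Delta+\cE_3)\,d\ell',\\
\Big|\Lambda-\frac\ell{2\pi}\Big|\le C\sL+C\int_{\ell_0}^\ell(\Delta+\cE_3)^2\,d\ell' .
\end{gathered}
\end{equation}
Apply Lemma~\ref{lem:key}(b) to $\omega-g$. For this, use Lemma~\ref{lem:outer} at levels in $[\ell_0/2,\ell_0]$ and the trivial bound at smaller levels. Together with part (c), this gives
\[
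|R|\le\sL^C\Delta+C\sL\cE_3 .
\]
The same bounds hold for $3\ell_0/4\le\ell\le\ell_0$, with the integrals omitted. Finally, Lemma~\ref{lem:eff} and \eqref{drift} give $|\dot\ell\,\partial_\ell d_j|\le C\sL\Delta$.

Let $q=|\delta-d_j(t,\ell(t))|$ along a trajectory, and subtract \eqref{eff} from \eqref{delta}. The nonlinear terms
\[
a(\cos2\delta-1),\qquad\Lambda(\sin2\delta-2\delta),\qquad(2\Lambda-\lambda)\delta
\]
are bounded by $C\lambda\Delta^3+\sL^C\Delta+C\ell_1\cE_3$. Therefore
\begin{equation}\label{qdot}
\dot q\le\lambda q+C\int_0^\ell(\cE_1+\cE_2)\,d\ell'+C\lambda\Delta^3+\sL^C\Delta+Ch^{k+1/3}+C\ell_1\cE_3 .
\end{equation}

\textbf{Step 3. Comparison.} Along trajectories, $\dot\xi=\lambda+O(\sL)$. For small $h$, this gives
\[
\dot\cE_1\ge\Big(\lambda+\frac{M_1\lambda}{1+\xi}+\frac1{2h}\Big)\cE_1,\qquad
\dot\cE_2\ge\Big(\frac{3\xi\lambda}{3+\xi}-C\sL\Big)\cE_2,\qquad
\dot\cE_3\ge(M_3-C)\ell_1\cE_3 .
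\]
We also have $\int_0^\ell\cE_i\,d\ell'\le C\lambda\cE_i/(1+\xi)$ for $i=1,2$. The terms in \eqref{qdot} are absorbed as follows.
\begin{itemize}
\item The integral of $\cE_1$ is absorbed by $M_1\lambda\cE_1/(1+\xi)$, if $M_1$ is large.
\item The terms $\sL^C\Delta$ and $h^{k+1/3}$ are $o(\cE_1/h)$.
\item Let $\xi_1$ be a large constant. For $\xi\ge\xi_1$ we have $\dot\cE_2\ge2\lambda\cE_2$. This covers $\lambda\cE_2$, the integral of $\cE_2$ and $C\lambda\Delta^3$, if $M_2$ is large. For $\xi\le\xi_1$, all terms containing $\Delta^3$ are $O(h^{3k+2}\sL)=o(\cE_1/h)$.
\item The terms containing $\cE_3$ are absorbed by $\dot\cE_3$, if $M_3$ is large.
\end{itemize}
Hence $\dot q-\lambda q\le\dot\cE-\lambda\cE$. Since $q<\cE$ at $t=0$, the inequality remains strict. This proves \eqref{claim}.

At $(t,\ell)=(h,\ell_1)$ we have $D=\delta_0$ and $\cE\le(M_2\delta_0^2+o(1))\delta_0$. If $\delta_0$ is small, Lemma~\ref{lem:eff} gives the first assertion, with $c_0=c\delta_0$. The second follows from the first and the definition of $\omega^\pm$. The third follows from \eqref{strain}, because $\int_0^{\ell_1}\Delta(h,\ell)\,d\ell\le C/h$.
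\end{proof}

\subsection{After the passage of the front}

Let $t_\ell$ be the time at which $\ell_f(t_\ell)=\ell$. For $\ell\ge\ell_f(t)$, define
\[
\Lambda_f(t)=\frac{\ell_f(t)}{2\pi},\qquad Y(t,\ell)=\int_{t_\ell}^t2\Lambda_f(t')\,dt' .
\]
From \eqref{front} we obtain, for small $t$,
\begin{equation}\label{Ybounds}
\frac14\ln\frac1t\,\ln\frac\ell{\ell_f(t)}\le Y\le C\ln^2\ell,\qquad
0\le\partial_\ell Y\le t_\ell\le\frac{C\ln\ell}\ell .
\end{equation}
For fixed $t$, we also obtain
\begin{equation}\label{Yasym}
Y(t,\ell)=\Big(\frac{k+1}2+o(1)\Big)\ln^2\ell\qquad\text{as }\ell\to\infty .
\end{equation}

Let $W(t,\ell)$ be the largest distance, modulo $\pi$, between the angles of two interface particles with levels in $[\ell-1,\ell+1]$. The two particles may belong to different interfaces. Thus $W$ is small when all interfaces at these levels are close to one line through the tip.

\begin{proposition}\label{prop:after}
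For every small $\varepsilon>0$ there are $C_\varepsilon,M,T>0$ such that, for $0<t\le T$ and $\ell\ge\ell_f(t)$,
\begin{align}
|A(t,\ell)-\Lambda_f(t)|&\le\varepsilon\Lambda_f(t),\label{S}\\
W(t,\ell)&\le\overline W(t,\ell):=M\exp\big(Mt\ln^2\ell-(1-2\varepsilon)Y(t,\ell)\big).\label{W}
\end{align}
Moreover, where $Y\ge C_\varepsilon$, the $j$-th interface lies within an angle $2\varepsilon$ of $j\pi/2$ for even $j$, and of $(j+\sigma_j)\pi/2$ for odd $j$. There $\omega=\omega^+$ for $2\varepsilon<\theta<\pi-2\varepsilon$, and $\omega=\omega^-$ on the opposite arc.
\end{proposition}

\begin{proof}
We take $\varepsilon\ll c_0$, then $M$ large, then $T$ small. We may assume that
\begin{equation}\label{Mt}
Mt\ln^2\ell\le1+\varepsilon Y .
\end{equation}
Indeed, if $t\le\sqrt{t_\ell}$, the left side is at most one. Otherwise $Y\ge c\ln^2\ell$.

Fix a large $N$, and put
\[
N(t)=N(1-Mt),\qquad E(t,\ell)=4e^{(\ell+2-N(t))/4},\qquad\overline W_N=\overline W+E .
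\]
We prove \eqref{S} and $W\le\overline W_N$ in the compact region $\{t\le T,\ \ell_f(t)\le\ell\le N(t)\}$. The proposition follows by letting $N\to\infty$. The region is empty for very small $t$, the function $A$ is continuous, and $W$ is upper semicontinuous. So it suffices to assume both bounds before a time $t$ and to improve them at time $t$. By \eqref{drift}, a particle in the region has been in it ever since it was overtaken by the front.

\textbf{Step 1. The interfaces turn.} By \eqref{key} and \eqref{S}, particles in the region satisfy
\[
|\dot\theta+\Lambda_f\sin2\theta|\le2\varepsilon\Lambda_f,\qquad|\dot\ell|\le2\Lambda_f .
\]
The second bound shows that the level of a particle has changed by at most $C\ln^2\ell$ since it met the front. By \eqref{Ybounds}, such a change affects $Y$ and $\ln\overline W$ only by $o(1)$ as $T\to0$.

When an interface particle meets the front, Proposition~\ref{prop:before} puts it at distance at least $c_0$ from the repelling directions $\pm\pi/2$, on the side prescribed by $\sigma_j$ if $j$ is odd. By the first bound, it never crosses these directions. It enters the asserted cone of half-angle $2\varepsilon$ by the time $Y=C_\varepsilon$, and stays there.

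In particular, $\omega$ is constant on the part of each half-line $\theta=\pm\pi/2$ that lies in the region. Its value is $\omega^\pm$, by Proposition~\ref{prop:before}. This proves the last assertions of the proposition. We choose $M$ so large that $\overline W\ge4$ wherever $Y\le C_\varepsilon+1$.

\textbf{Step 2. Aligned interfaces generate little velocity.} Consider a level where $\overline W_N<1/10$. There $\omega$ equals $\omega^+$ and $\omega^-$ on the two sides of a line, apart from a set of angular measure $O(\overline W_N)$. Such a two-valued profile is balanced. So \eqref{defA} gives
\begin{equation}\label{Aell}
|\partial_\ell A|\le C\overline W_N .
\end{equation}
This bound is trivial at the other levels.

Now take an interface particle $z$ of level $\ell$, and let $g_z$ be the profile equal to $\omega^\pm$ on the two sides of the line through $z$. Note that $|\partial_\ell\ln\overline W_N|\le1/4$, and that $\overline W_N\ge4$ at both ends of the region. We chain the bound on $W$ over consecutive unit intervals of levels. This shows that, at every level $\ell'$, the function $\omega-g_z$ is supported on a set of angular measure at most $C\overline W_N(t,\ell)e^{|\ell-\ell'|/2}$. Since $K(0)=K(\pi)=0$, Lemma~\ref{lem:key} gives
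\begin{equation}\label{local}
\Big|\Im B[\omega](z)-\frac{\omega^++\omega^-}4\Big|\le C\overline W_N\ln\Big(2+\frac1{\overline W_N}\Big)\le C\overline W_N\ln^2\ell .
\end{equation}

\textbf{Step 3. Improving the bound on $W$.} We have $W\le\pi/2$. So we may assume that $Y(t,\ell)\ge C_\varepsilon+1$ and $\ell\le N(t)-2$. Take two interface particles whose levels at time $t$ are in $[\ell-1,\ell+1]$. Let $d(t')$ be the distance between their angles modulo $\pi$, and let $\ell^+(t')$ be the larger of their levels.

Let $t_*$ be defined by $Y(t_*,\ell)=C_\varepsilon+1$. On $[t_*,t]$, both particles are in the cones of Step~1, and their levels differ by at most $C\ln^2\ell$. In those cones,
\[
\partial_\theta\Im(e^{-2i\theta}A)=-2\Re(e^{-2i\theta}A)\le-2(1-2\varepsilon)\Lambda_f .
\]
With \eqref{Aell} and \eqref{local}, we obtain
\[
\dot d\le-2(1-2\varepsilon)\Lambda_f\,d+C\ln^2\ell\,\big(\overline W(t',\ell)+E(t',\ell^+(t'))\big).
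\]
The constant $C$ does not depend on $M$.

We integrate this inequality. The function $e^{(1-2\varepsilon)Y}\overline W$ grows in time at the exponential rate $M\ln^2\ell$. By \eqref{drift}, $E(t',\ell^+(t'))$ grows at a rate of at least $MN/8$. Hence
\[
d(t)\le\frac{e^{C_\varepsilon+1}+C}M\,\overline W(t,\ell)+\frac{C\ln^2N}{MN}\,E(t,\ell)\le\frac12\overline W_N(t,\ell)
\]
if $M$ is large.

\textbf{Step 4. Improving the bound on $A$.} By \eqref{Mt} and \eqref{Ybounds},
\[
\int_{\ell_f(t)}^{N(t)}\overline W_N\,d\ell\le CM\int_{\ell_f(t)}^\infty\Big(\frac\ell{\ell_f(t)}\Big)^{-\frac18\ln(1/t)}d\ell+C\le\frac{CM}t .
\]
Proposition~\ref{prop:before} and \eqref{Aell} then give $|A-\Lambda_f|\le CM/t$. Since $\Lambda_f\ge c\ln(1/t)/t$, this is at most $\varepsilon\Lambda_f/2$ if $T$ is small.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:cross}]
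Fix a small $\varepsilon$, and take $T$ from Proposition~\ref{prop:after}. For fixed $t\le T$, the bounds \eqref{W}, \eqref{Mt} and \eqref{Yasym} give $W(t,\ell)\le\exp(-\frac25\ln^2\ell)$ for large $\ell$. This is summable over unit steps in $\ell$. Therefore the angles of the interface points converge modulo $\pi$ to some $\phi(t)\in[-2\varepsilon,2\varepsilon]$, with an error of at most $\varrho(e^{-\ell})$ at level $\ell$. The first assertion follows, with $e(t)=e^{i(\phi(t)+\varpi t)}$.

Proposition~\ref{prop:after} also holds with any smaller $\varepsilon$, on a shorter time interval. Hence $\phi(t)\to0$ and $A(t,\ell)/\Lambda_f(t)\to1$ as $t\to0$, uniformly in $\ell\ge\ell_f(t)$. The second assertion now follows from \eqref{key} and \eqref{front}.

Consider a particle that starts at a large level $\ell$. By \eqref{drift}, its level changes by $O(\ell t_\ell)=O(\ln\ell)$ before it meets the front. Afterwards $|\dot\ell|\le2\Lambda_f$, so the further change is $O(\ln^2\ell)$. This is the third assertion.
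\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:patch}]
Apply Theorem~\ref{thm:cross} with $g=\mathbf 1_Q$, in case (II) or (III). If $s_k<0$, then $\omega^+=1$ and $\omega^-=0$, which is the second alternative. If $s_k>0$, then $\omega^\pm=0$. By Proposition~\ref{prop:after}, both interfaces are then near $\theta=0$, so the patch is near the ray in direction $e(t)$.

It remains to prove \eqref{rate}. Fix $t$ and any small $\varepsilon$, and follow a particle of the patch that starts at a large level $\ell$. Its level changes by $O(\ln\ell)$ until $Y$ reaches $C_\varepsilon$. From then on, up to the time $T$ that Proposition~\ref{prop:after} provides for this $\varepsilon$, the particle lies in the cone $|\theta|\le2\varepsilon$. Thus $\dot\ell=-(1+O(\varepsilon))\Lambda_f$ during that period. In any remaining time, $\dot\ell$ is bounded independently of $\ell$. Since $\varepsilon$ is arbitrary, \eqref{Yasym} shows that the level of the particle at time $t$ is
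\[
\ell-\Big(\frac{k+1}4+o(1)\Big)\ln^2\ell,
\]
uniformly over such particles. Consequently $\Omega(t)\cap B_r(X(t))$ lies between the images of two sets $\Omega_0\cap B_{r'}$, both with
\[
r'=r\exp\Big(-\Big(\frac{k+1}4+o(1)\Big)\Big(\ln\ln\frac1r\Big)^2\Big).
\]
The flow preserves area, and \eqref{rate} follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rect}]
After a rigid motion, the corner under consideration is at the origin and $\Omega_0=(0,p)\times(0,q)$. The side that ends at the origin has length $q$. The kernel in \eqref{s0} is odd under $x_1\leftrightarrow x_2$, so the square $(0,\min(p,q))^2$ does not contribute. The rest of $\Omega_0$ lies on one side of the diagonal. Therefore $s_0$ has the sign of $q-p$, which settles the case $p\ne q$.

By scaling, it remains to consider $p=q=1$, where $s_0=0$. On both horizontal sides, the second component of $u_0$ equals $U(x_1)$, where
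\[
U(x)=\frac1{4\pi}\int_0^1\ln\frac{x^2+y^2}{(1-x)^2+y^2}\,dy .
\]
On both vertical sides, the first component equals $-U(x_2)$. Put $H(x)=\frac38x-U(x)+U(0)$. Then $H(0)=0$ and
\[
H'(x)=\frac1{2\pi}\Big(\arctan x+\arctan(1-x)-\frac\pi4\Big)>0\qquad\text{for }0<x<1,
\]
because the bracket is strictly concave and vanishes at both ends. So $H>0$ on $(0,1]$.

The normal component in \eqref{s1} equals $H(x_1)$ on the bottom, $H(x_2)$ on the right, $-H(x_1)$ on the top and $-H(x_2)$ on the left. Hence
\[
s_1=-\frac1\pi\int_0^1H(x)\Big(\frac1{x^2}+\frac{1-x^2}{(1+x^2)^2}\Big)\,dx<0,
\]
and Theorem~\ref{thm:patch} shows that the corner is flat.
\end{proof}

\section{Some Questions}\label{sec:questions}

\subsection{Later times}
We work up to a time $T$ before which the intact part of the cross dominates the rest of the flow. Later, the outer flow may compress the cusp along its axis and widen it over a range of scales. We do not know whether the velocity stays Lipschitz at the tip for all time. The corresponding all-time question for acute corners, raised in \cite{EJo}, is not settled here either.

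\subsection{Regularity up to the tip}
By Corollary~\ref{cor:rect} and \cite{Dan}, the boundary of a square patch has a tangent line at every point for small $t>0$. We expect that the tangent is continuous and that the velocity is Lipschitz in the whole plane. A proof would need estimates on the derivative of the boundary.

\subsection{Degenerate right angles}
The formula in Lemma~\ref{lem:eff} suggests a sequence of coefficients $s_0,s_1,s_2,\dots$, the first nonzero one of which decides the outcome. Can all of them vanish for a polygon? Can a patch without odd symmetry keep a right angle whose sides are smooth up to the tip?

\end{document}
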